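# Periodic points and entropy in block gluing shifts of finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** A multidimensional subshift has the shadowing property exactly when it is of finite type, and block gluing is a basic form of specification for such systems. In dimensions one and two, these properties together force dense periodic points and computable entropy. We show that both conclusions fail in higher dimensions. For every $d\ge 4$ there is a block gluing $\mathbb Z^d$ shift of finite type without periodic points. For every $d\ge 8$ the entropies of block gluing $\mathbb Z^d$ shifts of finite type are exactly the non-negative right recursively enumerable numbers.

## 1. Introduction

Bowen showed that an expansive, topologically mixing homeomorphism with the shadowing property has periodic specification (see [5, Proposition 23.20]). By Sigmund's theorem [15], its periodic measures are then dense among the invariant measures. Li and Oprocha [10] studied what remains without expansiveness. Periodic orbits may then disappear, but measures on odometers are still dense in every transitive system with shadowing.

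It is natural to ask what remains when expansiveness is kept and the acting group is $\mathbb Z^d$. A $\mathbb Z^d$-subshift has the shadowing property if and only if it is a shift of finite type (SFT) [12]. The simplest uniform version of specification is *block gluing*, introduced by Boyle, Pavlov and Schraudner [4]. It requires that any two patterns on boxes can be placed in one configuration once the boxes are a fixed distance apart.

For $d=1$ every mixing SFT is block gluing. For $d=2$, block gluing SFTs have dense periodic points [4], extending earlier work on strongly irreducible SFTs [11, 16]. Planar examples without periodic points are known when one hypothesis is dropped. Gangloff and Sablik [7] allow the gap to grow linearly with the size of the boxes, and Hochman [8] gives a strongly irreducible subshift which is not of finite type. To our knowledge, it has remained open whether a block gluing SFT in higher dimensions must have a periodic point (see [4, 7, 13]). Our first result gives a negative answer.

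**Theorem A.** *For every $d\ge4$ there is a non-empty $\mathbb Z^d$-SFT which is block gluing with gap $1$ and has no periodic points.*

An equicontinuous subsystem of a subshift is finite, so this system contains no odometers either. Thus neither Sigmund's theorem nor the odometer theorem of [10] extends to it.

Our second result concerns entropy. Hochman and Meyerovitch [9] proved that for $d\ge2$ the entropies of $\mathbb Z^d$-SFTs are the non-negative right recursively enumerable numbers. They also proved that strongly irreducible SFTs have computable entropy. Pavlov and Schraudner [13] showed that block gluing $\mathbb Z^2$-SFTs have computable entropy, and for $d\ge3$ they realized a class of computable numbers. With linearly growing gaps, every right recursively enumerable number occurs [7]. We determine the entropies that occur with a constant gap in all large dimensions.

**Theorem B.** *Let $d\ge8$. A number $\alpha\ge0$ is the topological entropy of a block gluing $\mathbb Z^d$-SFT if and only if it is right recursively enumerable.*

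**Corollary C.** *For every $d\ge8$ there is a block gluing $\mathbb Z^d$-SFT whose entropy is not computable and whose language is undecidable.*

A weaker form of undecidability appears already in dimension four.

**Theorem D.** *Let $d\ge4$. There is no algorithm which, given a $\mathbb Z^d$-SFT that is block gluing with gap $1$, computes its entropy with error at most $1/2$. Nor is there one which decides whether a given letter occurs in such an SFT.*

In all our constructions, two half-spaces are glued by inserting a wall between them. Walls were used to obtain block gluing in [4, 13]. From [13] we also take the idea of giving the wall-free region so many letters that walls do not affect the entropy. The coding of a real number by a Toeplitz word follows [9].

There are two new ingredients. The first is that two simple local rules force every region to be connected, through a chain of adjacent walls, to walls of arbitrarily large size (Lemma 3.3). The second is a way of passing an inequality between real numbers along such a chain with no loss of precision (Lemma 4.3).

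Our examples are not claimed to be strongly irreducible. The periodic point problem for strongly irreducible SFTs is not settled here, nor is the case $d=3$ of Theorem A.

Section 2 contains definitions and the two known constructions that we use. In Section 3 we study walls and prove Theorems A and D. Section 4 develops the comparison of real numbers by local rules. Theorem B and Corollary C are proved in Section 5.

## 2. Preliminaries

Logarithms are to base $2$, and $e_1,\dots,e_d$ is the standard basis of $\mathbb Z^d$. An *interval* is a non-empty set of consecutive integers, possibly infinite. A *box* is a product of intervals. We write $P_j$ for the projection of a box $P$ to the $j$-th axis, and call $|P_j|$ its *extent* in direction $j$.

### 2.1. Subshifts

A *subshift* is a closed shift-invariant set $X\subset A^{\mathbb Z^d}$, where $A$ is finite. It is an *SFT* if it is defined by finitely many forbidden finite patterns. A pattern containing none of them is *locally admissible*. A point is *periodic* if its orbit is finite.

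Let $\mathcal L_B(X)$ be the set of restrictions of points of $X$ to a finite box $B$. The *entropy* $h(X)$ is the limit of $|B|^{-1}\log|\mathcal L_B(X)|$ as all sides of $B$ tend to infinity.

A subshift $X$ is *block gluing with gap $g$* if for all $x,y\in X$ and all finite boxes $B,B'$ at $\ell^\infty$-distance greater than $g$, some $z\in X$ agrees with $x$ on $B$ and with $y$ on $B'$. Such boxes are separated by $g$ consecutive coordinate hyperplanes. Hence it suffices to glue two half-spaces across a slab of thickness $g$.

### 2.2. Computability

A real number is *right recursively enumerable* if it is the infimum of a computable sequence of rationals. Some such numbers are not computable. A $\mathbb Z$-subshift is *effective* if it is defined by a recursively enumerable set of forbidden words.

### 2.3. Two planar constructions

We use Robinson's Wang tiles [14]. They tile the plane, but not periodically. Some of the tiles are called *crosses*. A *run* of length $r$ in a tiled rectangle is a sequence of sites $(y,z),\dots,(y+r-1,z)$ of which only the first carries a cross. We need the following property.

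**(R)** *There is an integer $c_0$ such that every locally admissible tiling of a square of side $c_0n$ contains a run of length $n$.*

This is the local form of Robinson's hierarchy. His induction produces a supertile of side $2^k-1$ using only tiles within distance $O(2^k)$, and the middle row of a supertile has exactly one cross, at its centre.

We also use the simulation theorem of Aubrun and Sablik [1] and of Durand, Romashchenko and Shen [6]. It states that for every effective subshift $S\subset\Gamma^{\mathbb Z}$, the set of arrays $(s,t)\mapsto u(s)$ with $u\in S$ is the image of a $\mathbb Z^2$-SFT under a letter-to-letter map. We need the alphabet of the SFT to be independent of $S$.

**Lemma 2.1.** *For every effective subshift $S\subset\Gamma^{\mathbb Z}$ there is a $\mathbb Z^2$-SFT $Z$ over $\Gamma\times\{0,1,\#\}$ whose first components are exactly the arrays $(s,t)\mapsto u(s)$, $u\in S$.*

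*Proof.* Take the SFT given by the simulation theorem and code its letters by binary words of a common length $q$. Replace each row by a row of symbols $\#$ followed by $q$ rows in which the codes are written vertically. Add a $\Gamma$-component which is constant on each column and equals the image of every letter coded in that column. The vertical translates of the resulting arrays form the required SFT. ∎

## 3. Walls and periodic points

The aim of this section is to prove Theorems A and D. We first describe arrangements of walls by local rules and check that a new hyperplane can always be inserted. We then show that the rules force some walls to contain arbitrarily large squares. An aperiodic tiling placed on the walls therefore excludes periodic points.

A *colouring* is a map $\tau\colon\mathbb Z^d\to\{0,1,\dots,d\}$ satisfying the following rules.

- **(W1)** If $\tau(v)\ne\tau(v+e_j)$, then one of these two colours is $j$.
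- **(W2)** If three corners of a unit square in directions $j,k$ have the same colour $i\notin\{j,k\}$, then so does the fourth.

A *piece* of colour $i$ is a connected component of $\tau^{-1}(i)$ with respect to the steps $\pm e_j$, $j\ne i$. Pieces of colour $0$ are *cells*, and the other pieces are *walls*. A wall of colour $i$ lies in a hyperplane perpendicular to $e_i$.

**Lemma 3.1.** *Every piece is a box. Suppose that $P$ has colour $i$, that $j\ne i$, and that $P_j$ is bounded above. Then the sites just beyond the upper face of $P$ in direction $j$ lie in a single wall $W$ of colour $j$, and $W_k\supset P_k$ for all $k\ne j$. The same holds for lower faces.*

*Proof.* By (W2), interchanging two consecutive steps of different directions in a path in $P$ gives another path in $P$. So a shortest path in $P$ between two sites has no pair of opposite steps, since they could be brought together and cancelled. All reorderings of this path lie in $P$. Thus $P$ contains the box spanned by any two of its sites, and is itself a box.

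A site just beyond the face does not have colour $i$, so it has colour $j$ by (W1). These sites form a box perpendicular to $e_j$, and hence lie in one piece. ∎

We call $W$ the *parent* of $P$ in direction $e_j$, or $-e_j$ for the lower face. For a set $J$ of directions, the *$J$-ancestors* of $P$ are $P$ itself and all pieces obtained from it by repeatedly taking parents in directions $\pm e_j$, $j\in J$.

Since pieces are boxes, whether a finite set lies in one piece can be read from the colours on the smallest box containing it. Rules about sets of bounded diameter inside one piece are therefore local.

**Lemma 3.2.** *Let $\tau,\tau'$ be colourings, let $i$ be a direction and let $a\le b$. The map equal to $\tau$ on $\{v_i<a\}$, to $i$ on $\{a\le v_i\le b\}$ and to $\tau'$ on $\{v_i>b\}$ is a colouring. Its pieces are the inserted hyperplanes and the non-empty intersections of the old pieces with the respective half-spaces.*

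*Proof.* If two neighbours lie in different regions, then they differ by $e_i$ and one of them has colour $i$. This gives (W1). A unit square meeting two regions has $i$ among its directions and has two corners of colour $i$, so (W2) imposes nothing on it. The last assertion follows from Lemma 3.1. ∎

**Lemma 3.3.** *Let $J$ consist of three directions. For every piece $P$ and every $N$, some $J$-ancestor of $P$ has extent at least $N$ in a direction of $J$.*

*Proof.* Let $J=\{1,2,3\}$, and suppose that all these extents are less than $N$. Then every $J$-ancestor has parents in all directions of $J$ other than its own colour. In particular, there are $J$-ancestors of colour $1$ or $2$. Among them choose $P^0$ with the largest extent in direction $3$.

Let $P^{n+1}$ be the parent of $P^n$ in direction $e_2$ if $P^n$ has colour $1$, and in direction $e_1$ if $P^n$ has colour $2$. The intervals $P^n_3$ increase with $n$, so by maximality they are all equal.

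It follows that the upper faces of $P^n$ and $P^{n+1}$ in direction $3$ contain two neighbouring sites. The sites just above these have colour $3$ and differ by $e_1$ or $e_2$, so they lie in the same wall. Thus all the $P^n$ have the same parent $W$ in direction $e_3$.

If $P^n$ has colour $1$, then $P^{n+2}$ has colour $1$ and a strictly larger first coordinate. Since $W_1\supset P^n_1$ for every $n$, the interval $W_1$ is infinite. But $W$ is a $J$-ancestor of $P$, a contradiction. ∎

**Corollary 3.4.** *Let $J$ consist of four directions. For every piece $P$ and every $N$, some $J$-ancestor of $P$ has extent at least $N$ in two directions of $J$.*

*Proof.* Lemma 3.3 gives an ancestor with extent at least $N$ in some direction $c\in J$. Apply the lemma again to this ancestor and the set $J\setminus\{c\}$. By Lemma 3.1, the extent in direction $c$ does not decrease. ∎

We can now prove Theorem A.

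*Proof of Theorem A.* A point of $X$ consists of a colouring together with the following decoration. For each pair $j<k\le4$, every site whose colour is not $j$ or $k$ carries a Robinson tile. The tiles associated with the pair $(j,k)$ must match across every edge in direction $j$ or $k$ whose ends lie in the same piece. These rules are local, so $X$ is an SFT.

Any box can be decorated by pulling back a tiling of the plane under the projections $v\mapsto(v_j,v_k)$. Taking one cell equal to $\mathbb Z^d$ shows that $X\ne\emptyset$. To glue two half-spaces, insert one hyperplane as in Lemma 3.2 and decorate it in this way. The old pieces keep their decorations. So $X$ is block gluing with gap $1$.

Suppose that $x\in X$ is periodic. Then it is invariant under $q\mathbb Z^d$ for some $q\ge1$. By Corollary 3.4, some piece contains a square of side $q+1$ in two directions $j<k\le4$. Its tiles match, and its opposite boundary rows and columns are equal. This yields a periodic Robinson tiling of the plane, which is impossible. ∎

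*Proof of Theorem D.* Given a finite set $\mathcal T$ of Wang tiles, define an SFT $X_{\mathcal T}$ as follows. We take a colouring in which each piece is either flagged or unflagged, and we require every parent of a flagged piece to be flagged. Unflagged pieces carry nothing further. Flagged pieces are decorated as in the previous proof, with $\mathcal T$ in place of Robinson's tiles. In addition, each flagged site carries an arbitrary number from $\{1,\dots,4(d+1)\}$.

If $\mathcal T$ tiles the plane, we can glue by inserting a flagged hyperplane. The configurations with a single flagged cell give $h(X_{\mathcal T})\ge\log(d+1)+2$.

If $\mathcal T$ does not tile the plane, then it does not tile some finite square. By Corollary 3.4, no flagged piece can occur. We can then glue by inserting an unflagged hyperplane, and $h(X_{\mathcal T})\le\log(d+1)$.

In both cases $X_{\mathcal T}$ is block gluing with gap $1$. Either algorithm in the statement would thus decide whether $\mathcal T$ tiles the plane, contrary to Berger's theorem [2]. ∎

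## 4. Comparison of real numbers by local rules

For Theorem B we replace the flag by a real number, which will control the entropy of a cell and must not decrease from a piece to its parent. A finite piece holds only finitely many digits of this number.

Two requirements pull in opposite directions. The comparison must check enough digits for the inequality to survive an arbitrarily long chain of parents. It must also check no more digits than that chain guarantees, since otherwise a new wall could not be inserted. We therefore construct a comparison whose precision depends only on the box in which it takes place.

### 4.1. Regular words

Let $\Gamma=\{1,2\}\times\{0,1,2\}$, let $I$ be an interval and let $u\in\Gamma^I$. We call $u$ *$k$-regular* if there are $\xi\in\mathbb Z$ and digits $\omega_0,\dots,\omega_{k-1}\in\{0,1,2\}$ such that

$$
u(n)=(\ell,\omega_j)\quad\text{whenever } j<k,\ \ell\in\{1,2\},\ n+\xi\equiv \ell\,3^j \pmod{3^{j+1}}. \tag{4.1}
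$$

To *sieve* a set $S\subset I$ means to label its elements, in increasing order, cyclically by $1,2,0$, starting with any label. The elements labelled $0$ form the *remainder*. The sieving *reads the digit $a$ in $u$* if $u(n)=(\ell,a)$ for every $n\in S$ with label $\ell\in\{1,2\}$.

Thus $u$ is $k$-regular exactly when, starting from $I$ and passing to remainders, one can sieve $k$ times and read a digit each time. The set sieved at step $j=0,1,\dots$ is the intersection of $I$ with a residue class modulo $3^j$.

If $|S|\ge3$, at most one sieving of $S$ reads a digit in $u$. Indeed, a non-trivial shift of the labels changes either $1$ into $2$ or $2$ into $1$. So if $u$ is $k$-regular and $|I|\ge3^k$, its digits are unique, and we can put

$$
\operatorname{val}_k(u)=\sum_{j<k}\omega_j3^{-j-1}.
$$

Every subword of length at least $3^k$ has the same value. A letter $(\ell,a)$ is *active* if $\ell\le a$.

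**Lemma 4.1.** *Let $D\subset\mathbb Z^2$ be a finite rectangle with sides at least $3^k$, and let $u$ be $k$-regular on an interval containing $\{s+t:(s,t)\in D\}$. The number of $(s,t)\in D$ for which $u(s+t)$ is active is at most*

$$
\big(\operatorname{val}_k(u)+3^{-k}\big)|D|+4\cdot3^k .
$$

*Proof.* A residue class of $s+t$ modulo $q$ contains at most $|D|/q+q$ points of $D$. To see this, remove complete horizontal and vertical segments of length $q$ until both sides are less than $q$.

By (4.1), the active points are covered by $\omega_j\le2$ classes modulo $3^{j+1}$ for each $j<k$, together with one class modulo $3^k$. Adding the estimates gives the result. ∎

### 4.2. Sieve patterns

Let $E\subset\mathbb Z^2$ be a rectangle, possibly infinite. Define $r(E)\in\{0,1,\dots,\infty\}$ as the minimum, over all locally admissible Robinson tilings of $E$, of the supremum of the lengths of runs. We take this supremum to be $0$ when there is no cross. Clearly $r(E)\le r(E')$ if $E\subset E'$. By (R), $r(E)\ge\lfloor t/c_0\rfloor$ if both sides of $E$ are at least $t$. For $w\in E$ write $w^+=w+(1,0)$.

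A *sieve pattern* for $u\in\Gamma^I$ on $I\times E$ consists of a locally admissible Robinson tiling of $E$ and, for every $w\in E$, a set $S(w)\subset I$ with a sieving that reads some digit in $u$. We require that:

- $S(w)=I$ if $w$ carries a cross;
- $S(w^+)$ is the remainder of $S(w)$ if $w,w^+\in E$ and $w^+$ does not carry a cross.

Such patterns are described by nearest neighbour rules over a fixed alphabet. The site $(n,w)$ records the tile and the digit belonging to $w$, whether $n\in S(w)$, and a counter modulo $3$ which increases at each element of $S(w)$.

Following a run of length $k$ gives the next lemma.

**Lemma 4.2.** *If $u$ has a sieve pattern on $I\times E$, then $u$ is $k$-regular for every integer $k\le r(E)$.* ∎

### 4.3. Comparison patterns

A *comparison pattern* for $u,u'\in\Gamma^I$ on $I\times E$ consists of a locally admissible Robinson tiling of $E$ and, for every $w\in E$, three sets $S(w),S'(w),T(w)\subset I$ and a state, which is *working*, *terminal* or *closed*. The rules are as follows.

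1. If $w$ carries a cross, then all three sets equal $I$ and $w$ is not closed.
2. If $w$ is terminal, then $|T(w)|\le3$.
3. If $w$ is working, then all three sets are sieved. The sieving of $S(w)$ reads a digit $a$ in $u$, that of $S'(w)$ reads a dig$ $it $a'$ in $u'$, and $a\le a'$. No letters are read from $T(w)$.
4. If $w$ is working with $a=a'$, and $w^+\in E$ does not carry a cross, then $w^+$ is not closed and its three sets are the remainders of those at $w$.

Again these are nearest neighbour rules over a fixed alphabet. Rule 2 is enforced by a counter which is not allowed to exceed $3$. Sieve patterns and comparison patterns remain valid when restricted to smaller boxes.

Put $\lambda(I)=\min\{j\ge0:|I|<4\cdot3^j\}$, with $\lambda(I)=\infty$ for infinite $I$. Define the *depth* of $I\times E$ by

$$
\kappa(I\times E)=\min\{\lambda(I),\,r(E)\}.
$$

The depth is monotone under inclusion. Moreover, $|I|\ge3^k$ for every integer $0\le k\le\kappa(I\times E)$.

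**Lemma 4.3.** *Let $\kappa=\kappa(I\times E)$, and suppose that $u,u'\in\Gamma^I$ are $k$-regular for every integer $k\le\kappa$. A comparison pattern for $u,u'$ on $I\times E$ exists if and only if*

$$
\operatorname{val}_k(u)\le\operatorname{val}_k(u')\quad\text{for every integer } k\le\kappa. \tag{4.2}
$$

*Proof.* Let $\omega_j,\omega'_j$, $j<\kappa$, be the digits of $u,u'$. Condition (4.2) says that $\omega_j\le\omega_j'$ whenever all earlier digits agree.

Suppose that a pattern exists. Fix $j<\kappa$ such that all earlier digits agree. Since $j<r(E)$, there is a run $w_0,\dots,w_j$. We show by induction on $i\le j$ that $w_i$ is working and reads the digits $\omega_i,\omega'_i$.

By rules 1 and 4, $w_i$ is not closed, and its sets arise from $I$ by $i$ sievings. Since $i<\lambda(I)$, each of them has at least four elements. So $w_i$ is not terminal. By uniqueness of sieving, it reads $\omega_i$ and $\omega_i'$. This completes the induction, and rule 3 at $w_j$ gives $\omega_j\le\omega_j'$.

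Conversely, assume (4.2). Choose a Robinson tiling of $E$ in which all runs have length at most $r(E)$. Choose successive sievings $T_0=I,T_1,T_2,\dots$ such that, if $\lambda=\lambda(I)$ is finite,

$$
|T_\lambda|=\lfloor|I|/3^\lambda\rfloor\le3 .
$$

This is possible because any residue class modulo $3^\lambda$ can be reached by sieving.

Starting from each cross $w_0$, consider the sites $w_0,w_1,\dots$ of its maximal run. Call $w_j$ *reached* if $j\le\lambda$ and $\omega_i=\omega'_i$ for all $i<j$. At a reached site use the set $T_j$ and the sets obtained after $j$ steps of the sievings of $u$ and $u'$.

Declare a reached site $w_j$ working if $j<\lambda$, and terminal if $j=\lambda$. Declare all other sites closed. At a working site we have $j<\kappa$, so both digits can be read, and they satisfy rule 3 by (4.2). The remaining rules hold by construction. ∎

## 5. Realization of entropies

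In this section we prove Theorem B. Each cell will carry free bits whose density is governed by a regular word. Comparison patterns pass the value of this word to the ancestors of the cell, and large ancestors verify that it is at most a prescribed number $\rho$. This bounds the density in every cell up to a boundary error. A Peierls argument then shows that the bits lost on walls outweigh these errors.

Directions $1,2,3$ hold the patterns of Section 4. Directions $4,5,6,7$ are used for Corollary 3.4. Direction $d$ serves to make the entropy small.

Fix $d\ge8$, positive integers $m,p$, and a right recursively enumerable number $\rho\in[0,1)$.

Let $S_\rho\subset\Gamma^{\mathbb Z}$ consist of the sequences in which, for every $k$, all subwords of length $3^k$ are $k$-regular with $\operatorname{val}_k\le\rho$. The set of rationals greater than $\rho$ is recursively enumerable, so $S_\rho$ is effective. Let $Z$ be the SFT that Lemma 2.1 provides for $S_\rho$.

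Define $u_*\in\Gamma^{\mathbb Z}$ by (4.1) for all $j$, taking for $\xi$ a $3$-adic integer outside $\mathbb Z$, and taking the ternary digits of $\rho$ for which

$$
\operatorname{val}_k(u_*)=3^{-k}\lfloor3^k\rho\rfloor .
$$

Then $u_*\in S_\rho$, and its active letters have uniform density $\rho$. It has a sieve pattern on $\mathbb Z\times\mathbb Z^2$. To obtain one, take any Robinson tiling, follow the sievings of $u_*$ along each run, and use the empty set at sites belonging to no run.

### 5.1. The subshift

Put $J=\{4,5,6,7\}$ and $\sigma(v)=v_1+v_4+v_5+v_6+v_7$. Pieces whose colour lies in $\{0\}\cup J$ are called *decorated*. A point of $X=X(m,p,\rho)$ consists of the following data.

**(X1)** A colouring in which, on every line in direction $d$, each maximal segment of colour $d$ has length at least $2m$.

**(X2)** For each decorated piece $P$, a word $u_P\in\Gamma^{\sigma(P)}$ and a sieve pattern for it on $\sigma(P)\times P_2\times P_3$. A site $v\in P$ records $u_P(\sigma(v))$ and the letter of the sieve pattern at $(\sigma(v),v_2,v_3)$.

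**(X3)** For each decorated piece $P$ and each pair $c<e$ in $J$ not containing its colour, a function $\varphi$ of $(\sigma(v),v_e)$ with values in $\{0,1,\#\}$. A site $v\in P$ displays the letter $\big(u_P(\sigma(v)),\varphi(\sigma(v),v_e)\big)$ at position $(\sigma(v),v_e)$. On each plane in directions $c,e$, the sites of $P$ must display a locally admissible pattern of $Z$.

**(X4)** Each wall $W$ of colour $j\in J$ has one *contact layer* for each of its two sides. Suppose that $W$ is the parent of a decorated piece $P$, and let $F\subset W$ be the set of sites adjacent to $P$. On every slice of $F$ in directions $1,2,3$, the layer facing $P$ holds a comparison pattern for two words: first the word read in $P$ along direction $1$, and second the word read in $W$. On $F$ this layer does not depend on $v_d$. Outside all such sets $F$, the layer is blank.

**(X5)** Each cell $P$ has a *phase* of the form $v_d+\text{const}\pmod m$. Its sites of phase $0$ are *free*. A free site $v$ carries an arbitrary binary word, of length $p+1$ if $u_P(\sigma(v))$ is active and of length $p$ otherwise.

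All these conditions are local. For instance, a function on a box depends only on $(\sigma(v),v_2,v_3)$ if and only if it is unchanged by the following steps whenever they stay in the box: $e_i-e_j$ with $i,j\in\{1\}\cup J$, and $e_i$ with $i\ge8$. The other dependence conditions are treated in the same way. Hence $X$ is an SFT.

Apart from the phase and the binary words, the alphabet depends only on $d$. Using $u_*$, its sieve pattern and a point of $Z$ above it, we can satisfy (X2) and (X3) on any box. We call this the *standard decoration*. A single cell with the standard decoration shows that $X\ne\emptyset$.

For a decorated piece $P$, write $\kappa(P)=\kappa(P_1\times P_2\times P_3)$.

**Lemma 5.1.** *Let $P$ be a decorated piece of a point of $X$, and let $k\le\kappa(P)$ be an integer. Then $u_P$ is $k$-regular and $\operatorname{val}_k(u_P)\le\rho$.*

*Proof.* Every $J$-ancestor $Q$ of $P$ is decorated, and $\kappa(Q)\ge\kappa(P)$ by Lemma 3.1. By Lemma 4.2, each $u_Q$ is $k$-regular. By (X4) and Lemma 4.3, the value $\operatorname{val}_k$ does not decrease when we pass to a parent in a direction of $J$.

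By Corollary 3.4, some $J$-ancestor $Q$ has extents as large as we wish in two directions $c<e$ of $J$. By (X3), it displays a locally admissible pattern of $Z$ on a correspondingly large square. If the square is large enough, compactness shows that its central part, of side $3^k$, occurs in $Z$. So some subword of $u_Q$ of length $3^k$ occurs in $S_\rho$. Therefore $\operatorname{val}_k(u_P)\le\operatorname{val}_k(u_Q)\le\rho$. ∎

**Proposition 5.2.** *The subshift $X$ is block gluing.*

*Proof.* Let $x,y\in X$. To glue in a direction $i\notin J$, insert $2m$ hyperplanes of colour $i$ as in Lemma 3.2. They need no decoration, and (X1) is preserved. All other data are restrictions of valid data, so the result lies in $X$.

To glue in a direction $j\in J$, keep $x$ on $\{v_j<0\}$ and $y$ on $\{v_j>0\}$. Insert the wall $W=\{v_j=0\}$ with the standard decoration. On walls of colour $j$ lying in $\{v_j=\pm1\}$, erase the contact layer facing $W$. It remains to fill in the contact layers of $W$.

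Let $P$ be a decorated piece of the new colouring whose parent is $W$. It is the truncation in direction $j$ of a piece of $x$ or $y$, and this truncation does not change its projections in directions $1,2,3$. Apply Lemma 5.1 to the original piece. For every integer $k\le\kappa(P)$, each word read in $P$ along direction $1$ is $k$-regular, with value at most $\rho$. That value is a multiple of $3^{-k}$, so it is at most $\operatorname{val}_k(u_*)$.

Lemma 4.3 now supplies a comparison pattern on every slice of the set of sites adjacent to $P$. The words do not depend on $v_d$, so the patterns can be chosen independently of $v_d$. Different pieces on the same side of $W$ use disjoint sets of sites. We obtain a point of $X$ which agrees with $x$ on $\{v_j\le-2\}$ and with $y$ on $\{v_j\ge2\}$. ∎

### 5.2. The entropy

**Proposition 5.3.** *There is a constant $C_1$, depending only on $d$, such that if $p\ge C_1\log(2m)$, then*

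$$
h\big(X(m,p,\rho)\big)=\frac{p+\rho}{m}.
$$

*Proof.* A single cell with the standard decoration has $(p+\rho)/m$ free bits per site. This gives the lower bound.

For the upper bound, let $B=[0,n)^{d-1}\times[0,mn)$. Divide $B$ into $n^d$ *blocks*, each consisting of $m$ consecutive sites in direction $d$, and identify the blocks with the points of $[0,n)^d$. Given $x\in X$, call a block *bad* if it contains a wall site or lies on the boundary of $[0,n)^d$. Let $s$ be the number of bad blocks. The *skeleton* of a pattern is all its data except the binary words. Below, $C$ denotes constants depending only on $d$.

**Step 1: there are at most $C^s$ possible sets of $s$ bad blocks.**

Start at a wall site of colour $i$ and choose $j\ne i$. Walk in direction $e_j$ until a wall of colour $j$ is reached, then in direction $e_i$ until a wall of colour $i$ is reached, and so on. By (W1), this path consists of wall sites, and it eventually leaves $B$.

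So the bad blocks form a connected set containing the origin. The number of such subsets of $\mathbb Z^d$ of size $s$ is at most $C^s$.

**Step 2: for each set of $s$ bad blocks there are at most $(Cm)^{Cs}$ skeletons.**

By (W1) and (X1), the colour changes at most twice along a block. The data in (X2) and (X3) change only where the colour changes. A contact layer changes only where the colour changes on the block itself or on the adjacent block that the layer faces. The phase has $m$ possibilities. Hence one block has at most $(Cm)^C$ skeletons.

Inside a cell, the skeleton is invariant under $e_1-e_4$. This includes (X3), where $e\ne4$. So a block at $\ell^\infty$-distance greater than $1$ from all bad blocks has the same skeleton as its translate by $e_1-e_4$. Iterating, the whole skeleton is determined by the at most $3^ds$ blocks within distance $1$ of a bad block.

**Step 3: each block has at most one free site, and the total number $f$ of free sites in $B$ satisfies**

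$$
f\le n^d-\tfrac13\big(s-2dn^{d-1}\big). \tag{5.1}
$$

On a line in direction $d$, a wall site next to a cell site has colour $d$. By (X1), every maximal segment of wall sites on such a line therefore has length at least $2m$. So the cell sites of a block are consecutive, and at most one of them is free.

Moreover, each bad block not on the boundary is equal or adjacent in direction $d$ to a block consisting only of wall sites. At least $(s-2dn^{d-1})/3$ blocks of $B$ thus have no free site. This proves (5.1).

**Step 4: at most $\rho f+Cs$ free sites of $B$ carry an active letter.**

Let $Q$ be a cell, and let $Q'$ be a non-empty intersection of $Q\cap B$ with a hyperplane $\{v_d=\text{const}\}$ on which $Q$ has phase $0$. Let $t$ be the shortest side of $Q'$ in directions $1,\dots,d-1$. By (R) and the definition of depth, $\kappa(Q)\ge\log_3t-C$. We can therefore choose an integer $0\le k\le\kappa(Q)$ with $t/C\le3^k\le t$.

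Apply Lemmas 5.1 and 4.1 to each slice $D$ of $Q'$ in directions $1,4$. Since $3^k\le t\le|D|/t$, this slice has at most $\rho|D|+C|D|/t$ active sites. Consequently $Q'$ has at most

$$
\rho|Q'|+C|Q'|/t
$$

active sites.

Now $|Q'|/t$ is the number of sites on a face of $Q'$ perpendicular to its shortest side. Each of these is a free site whose block is bad or adjacent to a bad block. Each block has at most one free site, so the sum of $|Q'|/t$ over all the sets $Q'$ is at most $(2d+1)s$. This proves Step 4.

By Steps 3 and 4, the number of free bits in a pattern with $s$ bad blocks is at most

$$
(p+\rho)f+Cs\le(p+\rho)n^d-\frac{ps}{3}+dp\,n^{d-1}+Cs .
$$

Together with Steps 1 and 2, this gives

$$
|\mathcal L_B(X)|\le 2^{(p+\rho)n^d+dp\,n^{d-1}}\sum_{s\ge1}\Big((Cm)^C\,2^{-p/3}\Big)^s .
$$

If $p\ge C_1\log(2m)$ with $C_1$ large enough, the series has sum at most $1$. Taking logarithms, dividing by $|B|=mn^d$ and letting $n\to\infty$ completes the proof. ∎

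*Proof of Theorem B.* The entropy of every SFT is right recursively enumerable [9]. Conversely, the value $0$ is realized by a single fixed point.

Let $\alpha>0$ be right recursively enumerable. Choose $m$ so large that $p=\lfloor m\alpha\rfloor$ is positive and at least $C_1\log(2m)$. Then $\rho=m\alpha-p$ is right recursively enumerable and lies in $[0,1)$. By Propositions 5.2 and 5.3, the SFT $X(m,p,\rho)$ is block gluing and has entropy $\alpha$. ∎

*Proof of Corollary C.* Apply Theorem B to a positive right recursively enumerable number which is not computable. Let $X$ be the resulting SFT and let $g$ be its gap. Gluing cubes of side $n$ along a grid, one direction at a time, gives

$$
\frac{\log|\mathcal L_{[0,n)^d}(X)|}{(n+g)^d}\le h(X)\le\frac{\log|\mathcal L_{[0,n)^d}(X)|}{n^d}.
$$

The difference between the two bounds tends to zero. If the language of $X$ were decidable, both bounds would be computable, and so would $h(X)$. ∎

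In three dimensions, Lemma 3.3 produces long walls but does not force them to be wide. This leaves the following questions.

**Question 5.4.** Does every block gluing $\mathbb Z^3$-SFT have a periodic point? What is the least $d$ for which a block gluing $\mathbb Z^d$-SFT can have non-computable entropy?

By [13] and Theorem B, the answer to the second question lies between $3$ and $8$.

## References

[1] N. Aubrun and M. Sablik, *Simulation of effective subshifts by two-dimensional subshifts of finite type*, Acta Appl. Math. **126** (2013), 35–63.

[2] R. Berger, *The undecidability of the domino problem*, Mem. Amer. Math. Soc. **66** (1966).

[3] R. Bowen, *Periodic points and measures for Axiom A diffeomorphisms*, Trans. Amer. Math. Soc. **154** (1971), 377–397.

[4] M. Boyle, R. Pavlov and M. Schraudner, *Multidimensional sofic shifts without separation and their factors*, Trans. Amer. Math. Soc. **362** (2010), 4617–4653.

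[5] M. Denker, C. Grillenberger and K. Sigmund, *Ergodic theory on compact spaces*, Lecture Notes in Math. 527, Springer, 1976.

[6] B. Durand, A. Romashchenko and A. Shen, *Fixed-point tile sets and their applications*, J. Comput. System Sci. **78** (2012), 731–764.

[7] S. Gangloff and M. Sablik, *Quantified block gluing for multidimensional subshifts of finite type: aperiodicity and entropy*, J. Anal. Math. **144** (2021), 21–118.

[8] M. Hochman, *Irreducibility and periodicity in $\mathbb Z^2$ symbolic systems*, Discrete Analysis (2025).

[9] M. Hochman and T. Meyerovitch, *A characterization of the entropies of multidimensional shifts of finite type*, Ann. of Math. **171** (2010), 2011–2038.

[10] J. Li and P. Oprocha, *Properties of invariant measures in dynamical systems with the shadowing property*, arXiv:1611.00621.

[11] S. Lightwood, *Morphisms from non-periodic $\mathbb Z^2$ subshifts I: constructing embeddings from homomorphisms*, Ergodic Theory Dynam. Systems **23** (2003), 587–609.

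[12] P. Oprocha, *Shadowing in multi-dimensional shift spaces*, Colloq. Math. **110** (2008), 451–460.

[13] R. Pavlov and M. Schraudner, *Entropies realizable by block gluing $\mathbb Z^d$ shifts of finite type*, J. Anal. Math. **126** (2015), 113–174.

[14] R. M. Robinson, *Undecidability and nonperiodicity for tilings of the plane*, Invent. Math. **12** (1971), 177–209.

[15] K. Sigmund, *On dynamical systems with the specification property*, Trans. Amer. Math. Soc. **190** (1974), 285–299.

[16] T. Ward, *Automorphisms of $\mathbb Z^d$-subshifts of finite type*, Indag. Math. **5** (1994), 495–504.
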